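\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\allowdisplaybreaks
\newtheorem{teor}{Theorem}[section]
\newtheorem{lemm}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{coro}[teor]{Corollary}
\newtheorem{defi}[teor]{Definition}
\theoremstyle{remark}
\newtheorem{osse}[teor]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\io}{\int_\Omega}
\newcommand{\dix}{\,\mathrm{d}x}
\newcommand{\dis}{\,\mathrm{d}s}
\newcommand{\dir}{\,\mathrm{d}r}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\BB}{\mathsf{B}}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\epsi}{\varepsilon}
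\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Lamellar Ground States for the Functionalized Cahn--Hilliard,\\
Swift--Hohenberg and Ohta--Kawasaki Energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the ground states of the free energy that drives the sixth-order functionalized Cahn--Hilliard equation with logarithmic potential, when the functionalization parameter is negative and small. In every space dimension, the least energy per unit volume is that of a one-dimensional periodic profile, and only rotations and translations of this profile attain it. The smallness condition depends neither on the dimension nor on the size of the domain. The same holds near the onset of instability for a class of isotropic energies containing the Swift--Hohenberg energy and the Ohta--Kawasaki energy of symmetric diblock copolymers. This proves the conjectured optimality of stripes for these models in the weak segregation regime. The proof rests on a null Lagrangian that turns the excess energy into a sum of squares.
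\end{abstract}

\noindent{\bf AMS (MOS) subject classification:}~~35B36, 35J35, 49K20, 82D60.

\section{Introduction}
\label{sec:intro}

This paper is concerned with the minimizers of the free energy
\begin{equation}\label{defiE}
 \calE(u)=\io\Big[\frac12\big|-\Delta u+f(u)\big|^2+\eta\Big(\frac12|\nabla u|^2+F(u)\Big)\Big]\dix ,
\end{equation}
where $\Omega$ has dimension $n\ge2$, $f=F'$, and
\begin{equation}\label{defiF}
 F(r)=\frac12(1+r)\ln(1+r)+\frac12(1-r)\ln(1-r)-\frac\lambda2r^2 .
\end{equation}
We take $\lambda>1$, so that $F$ has two wells. The mass-conserving gradient flow of $\calE$ is the sixth-order system
\begin{equation}\label{flow}
 \partial_tu=\Delta\mu,\qquad \mu=-\Delta\omega+f'(u)\omega+\eta\omega,\qquad \omega=-\Delta u+f(u).
\end{equation}
Schimperna and Wu \cite{SW} proved that \eqref{flow} is well posed, dissipates $\calE$, and has a global attractor. An energy stable discretization was analyzed in \cite{CJW}. These results leave open which patterns the energy selects.

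That question is the reason for considering $\eta<0$. In this case $\calE$ is the functionalized Cahn--Hilliard energy, a model for amphiphilic mixtures \cite{GS,PW,PZ}. It rewards the creation of interface, and layers, tubes, droplets and networks compete for the minimum.

The same question arises for two classical models of modulated phases. They are the Swift--Hohenberg energy \cite{SH}, whose conserved flow is the sixth-order phase-field crystal equation, and the Ohta--Kawasaki energy \cite{OK}. In suitable units they read
\begin{align}
 \calF_{SH}(u)&=\io\Big[\frac12|\Delta u+u|^2-\frac\epsi2u^2+\frac14u^4\Big]\dix,\label{SH}\\
 \calF_{OK}(u)&=\io\Big[\frac12|\nabla u|^2+\frac12|\nabla(-\Delta)^{-1}u|^2-\frac{2+\epsi}2u^2+\frac14u^4\Big]\dix,\qquad \io u\dix=0.\label{OK}
\end{align}
The uniform state loses its stability at $\epsi=0$. For small $\epsi>0$, mode expansions and simulations have long indicated that the ground states are straight periodic stripes, or \emph{lamellae} (see \cite{CH,CPW}). A proof has to show that an energy invariant under all rigid motions selects one direction and one period, in domains of arbitrary size.

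In one dimension, periodic minimizers were obtained by Leizarowitz and Mizel \cite{LM} for second-order energies and by M\"uller \cite{Mu} for energies of type \eqref{OK}. For Ohta--Kawasaki models in higher dimensions, one knows that the energy of minimizers is evenly distributed \cite{ACO,Sp}. In the sharp-interface model, lamellae are also known to be optimal when the nonlocal term is weak relative to the size of the domain, or when the domain is thin \cite{AFM,MS}. Exact stripe formation at arbitrary volume was proved for Ising models with competing interactions in \cite{GiS}, and for continuum models with cubic symmetry in \cite{DR1}, following \cite{GR}. The closest result we know is that of Daneri and Runa \cite{DR2}, who treat an isotropic sharp-interface energy with power-law repulsion in a regime of very wide stripes. To our knowledge, the ground states of \eqref{defiE}, \eqref{SH} and \eqref{OK} in large domains of dimension $n\ge2$ had not been identified for any value of the parameters at which they are nonconstant.

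We prove the following, in every dimension:
\begin{itemize}
\item[(A)] for small $\eta<0$, the ground states of $\calE$ are lamellae, and any state of nearly minimal energy is locally close to a lamella outside a small set (Theorem~\ref{thm:FCH});
\item[(B)] for small $\epsi>0$, the same is true for a class of isotropic, possibly nonlocal, energies including \eqref{SH} and \eqref{OK} (Theorem~\ref{thm:gen}).
\end{itemize}
The difficulty lies in the uniformity with respect to $\Omega$. On a fixed torus, bifurcation theory reduces the problem to finitely many modes, but the range of parameters it covers shrinks to zero as the torus grows. At fixed parameters and large volume, a whole shell of wave vectors is unstable. The competitors then include quasiperiodic patterns, curved layers, and all arrangements of defects. Our argument has three ingredients.

The first is an identity. Suppose that $\Delta v+v=0$ on a torus. Let $\BB$ and $\bb$ be the tangential and the mixed block of $D^2v$ with respect to the level sets of $v$. Then
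\begin{equation}\label{model}
 \io\Big(\frac83v^4-4v^2+1\Big)\dix=\io\Big[\big(v^2+|\nabla v|^2-1\big)^2+\frac{|\nabla v|^2}2\big(3(\tr\BB)^2+4|\bb|^2+|\BB|^2\big)\Big]\dix .
\end{equation}
The left-hand side is the limit of the rescaled excess energy. The right-hand side vanishes only on plane waves.

Second, an approximate version of \eqref{model} would leave an error proportional to $|\Omega|$, which is too large to identify the minimizers. We therefore deform the null Lagrangian behind \eqref{model} so that it is exact on the true periodic profile. This amounts to solving two linear ordinary differential equations. We also truncate it, so that no pointwise bound on the competitors is needed.

Third, we treat nonlocal terms by writing the harmonics of the profile as functions of the profile itself. When composed with an arbitrary competitor, these functions are approximate eigenfunctions of the Laplacian. This lets us replace the nonlocal term by a local one, with an error controlled by the squares in the identity.

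Several of these tools have a history. The quantity $v^2+|\nabla v|^2$ is a $P$-function as in Modica's estimate \cite{Mo}. The splitting of the Hessian along level sets is that of Sternberg and Zumbrun \cite{SZ}, and our null Lagrangian is a weighted form of the one in Reilly's formula \cite{Re}. Null Lagrangians were used to prove the optimality of one-dimensional walls for the Aviles--Giga energy by Jin and Kohn \cite{JK}, and as a general source of lower bounds in \cite{CBFG}.

The results are stated in Section~\ref{sec:main}. In Section~\ref{sec:profile} we bring the energies to a common form and construct the profile. Section~\ref{sec:est} contains the estimates, and Section~\ref{sec:uniq} identifies the minimizers and completes the proofs.

\section{Main results}
\label{sec:main}

\subsection{Preliminaries}

We call $\Omega$ \emph{admissible} if it is a flat torus $\RR^n/\Lambda$ (with $\Lambda$ any lattice), a rectangular box, or a bounded smooth convex domain of $\RR^n$. Functions on a torus are identified with periodic functions on $\RR^n$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\Omega)$.

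Let $A=-\Delta$, with domain $D(A)$ consisting of the functions in $H^2(\Omega)$ that satisfy $\partial_{\bn}u=0$ on the boundary, if there is one. Functions of $A$, and their quadratic forms, are defined by eigenfunction expansion. The dual of $H^1(\Omega)$ carries the norm $\|g\|_{-1}=\|(1+A)^{-1/2}g\|$.

Let $\beta(r)=f(r)+\lambda r=\operatorname{artanh}r$. The energy $\calE(u)$ is given by \eqref{defiE} if $u\in D(A)$, $|u|<1$ a.e.\ and $\beta(u)\in L^2(\Omega)$. Otherwise it is $+\infty$.

The second class of energies is
\begin{equation}\label{defiFgen}
 \calF(u)=\frac12\big(u,M(A)u\big)+\io\Big(W(u)-\frac\epsi2u^2\Big)\dix,\qquad M(t)=\frac{(t-1)^2}{\kappa(t)},
\end{equation}
under the following assumptions.
\begin{itemize}
\item[(K)] The function $\kappa$ is continuous on $[0,\infty)$ and positive on $(0,\infty)$. On $[\frac12,\infty)$ it is of class $C^2$, with $\kappa'$ and $\kappa''$ bounded.
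\item[(W)] The Borel function $W:\RR\to[0,+\infty]$ is even and smooth near $0$, where $W(r)=\frac14r^4+O(r^6)$. Moreover, $W(r)\ge c\min\{r^4,r^2\}$ on $\RR$ for some $c>0$.
\end{itemize}
If $\kappa(0)=0$, then $M(0)=+\infty$, and finite energy forces $u$ to have zero mean. The choices $\kappa=1$ and $\kappa(t)=t$ give \eqref{SH} and \eqref{OK}. A screened Coulomb interaction corresponds to $\kappa(t)=t+c$, and the symbol $(|\xi|-1)^2$ of dipolar films to $\kappa(t)=(1+\sqrt t)^2$. After multiplying $u$ by a constant, (W) also covers the potential \eqref{defiF} minus its quadratic part.

\subsection{Lamellar ground states and main results}

A \emph{profile} is an even $C^2$ function $U_*$ on $\RR$ that is strictly decreasing on $[0,\pi]$ and satisfies $U_*(\theta+\pi)=-U_*(\theta)$. Given a profile and a wave number $k_*>0$, a \emph{lamella} is a function
\[
 x\mapsto U_*(k_*\,\nu\cdot x+\theta_0),\qquad |\nu|=1,\quad\theta_0\in\RR .
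\]
For $\ell,\iota>0$, let $\calS_{\ell,\iota}(u)$ be the set of points $x\in\Omega$ such that $B_{2\ell}(x)\subset\Omega$ and the distance in $L^2(B_\ell(x))$ from $u$ to the set of lamellae exceeds $\iota$. On a torus the first condition is omitted.

\begin{defi}\label{def:lam}
An energy $\calG$ has \emph{lamellar ground states} if there are a profile $U_*$, a wave number $k_*$ and a number $e_*$ such that the following hold for every $n\ge2$, every admissible $\Omega$ and every $u\in L^2(\Omega)$.
\begin{itemize}
\item[\rm(i)] $\calG(u)\ge e_*|\Omega|$.
\item[\rm(ii)] Equality holds if and only if $u$ is a lamella belonging to $D(A)$.
\item[\rm(iii)] For all $\ell,\iota>0$ there is a constant $C$, independent of $u$ and of the $n$-dimensional domain $\Omega$, such that
$|\calS_{\ell,\iota}(u)|\le C\big(\calG(u)-e_*|\Omega|\big)$.
\end{itemize}
\end{defi}

\begin{teor}[Functionalized Cahn--Hilliard energy]\label{thm:FCH}
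There is an absolute constant $c_*>0$ such that $\calE$ has lamellar ground states whenever
\[
 \lambda>1,\qquad -c_*\min\{1,\lambda-1\}\le\eta<0 .
\]
As $\eta/\min\{1,\lambda-1\}\to0$, we have $|\eta|^{-1/2}U_*\to\cos$ uniformly, $k_*\sim\sqrt{\lambda-1}$ and $e_*\sim-|\eta|^3/32$.
\end{teor}

\begin{teor}[Swift--Hohenberg, Ohta--Kawasaki and related energies]\label{thm:gen}
Assume {\rm(K)} and {\rm(W)}. There is $\epsi_*>0$, depending only on $\kappa$ and $W$, such that $\calF$ has lamellar ground states for $0<\epsi\le\epsi_*$. As $\epsi\to0$, we have $(4\epsi/3)^{-1/2}U_*\to\cos$ uniformly, $k_*\to1$ and $e_*\sim-\epsi^2/6$.
\end{teor}

A lamella belongs to $D(A)$ on $\RR^n/\Lambda$ exactly when $k_*\nu\cdot\Lambda\subset2\pi\mathbb Z$. In a box, such a lamella exists exactly when one side is a multiple of $\pi/k_*$. On all these domains, however large, the global minimizers are thus precisely the lamellae that fit. They have zero mean, so they are also the minimizers under the constraint $\io u\dix=0$. On other domains, lamellar order holds locally outside a set whose volume is of surface order.

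\begin{coro}[Large domains]\label{cor:large}
In the setting of Theorem~\ref{thm:FCH}, fix an admissible $\Omega$. Let $u_L$ minimize $\calE$ on $L\Omega$, with or without the constraint of zero mean. Then, for all $\ell,\iota>0$, as $L\to\infty$,
\[
 \calE(u_L)=e_*|L\Omega|+O(L^{n-1}),\qquad |\calS_{\ell,\iota}(u_L)|=O(L^{n-1}).
\]
The same holds for \eqref{SH} and \eqref{OK} with $0<\epsi\le\epsi_*$, if $\Omega$ is a cube with periodic or Neumann conditions.
\end{coro}

\begin{osse}
By \cite[Theorem~2.4]{SW}, $\calE$ does not increase along weak solutions of \eqref{flow}. On a smooth convex domain of $\RR^3$, Theorem~\ref{thm:FCH} therefore gives $|\calS_{\ell,\iota}(u(t))|\le C(\calE(u(0))-e_*|\Omega|)$ for all $t\ge0$. This stability estimate is uniform in time and in the domain.
\end{osse}

\begin{osse}
We do not compute $c_*$ and $\epsi_*$, and we make no claim about strong segregation. Nor do we identify the minimizers with prescribed nonzero mean, for which hexagonal and cubic phases are expected in part of the phase diagram \cite{CPW}. The evenness of the potential is used in an essential way to solve \eqref{odechi}.
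\end{osse}

\section{Existence of the lamellar profile}
\label{sec:profile}

It suffices to consider an arbitrary sequence of parameters along which $\eta/\min\{1,\lambda-1\}\to0$, respectively $\epsi\to0$, and to prove the assertions for all but finitely many of its terms. We omit the index of the sequence. Limits and the symbol $o(1)$ refer to it. In this section and the next, these limits and the constants $c,C>0$ are uniform with respect to $n$, $\Omega$ and the functions on $\Omega$ under consideration. The constants are also independent of the index.

We fix a smooth function $\vartheta:[0,\infty)\to[0,1]$ with $\vartheta=1$ on $[0,2]$ and $\vartheta=0$ on $[3,\infty)$.

\subsection{Rescaling}
\label{subsec:scale}

Set $V_0(r)=\frac83r^4-4r^2$. We reduce both theorems to the study of
\begin{equation}\label{defiI}
 \calI(v)=\frac1{2\delta}\big(z,\kappa(A)^{-1}z\big)+\io V(v)\dix,\qquad z=-Av-\phi(v),
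\end{equation}
under the following hypotheses.
\begin{itemize}
\item[(H1)] We have $0<\delta\to0$. The function $\phi$ is odd, and $V:\RR\to(-\infty,+\infty]$ is even. On every compact interval, they are eventually smooth, and $\phi\to-r$, $V\to V_0$ in $C^\infty$. For a fixed $r_0\ge8$ we have $V(r)\ge400r^2$ when $|r|\ge r_0$.
\item[(H2)] One of the following holds:
\begin{itemize}
\item[(a)] $\kappa\equiv1$, and $|\phi(r)|\le|r|$, $V(r)\ge V_0(r)$ for all $r$;
\item[(b)] $\kappa$ is a fixed function satisfying (K), and $\phi(r)=-r$.
\end{itemize}
\end{itemize}

For $\calF$, put $u=av$ with $a^2=4\epsi/3$. Then $\calF(u)=\frac{\epsi^2}6\calI(v)$, with $\delta=\epsi/8$, $\phi(r)=-r$ and $V(r)=\frac{32}3a^{-4}W(ar)-4r^2$. By (W), hypothesis (H1) holds and we are in case (b).

For $\calE$, we use $\|\nabla u\|^2=(\omega-f(u),u)$ and complete the square:
\[
 \calE(u)=\io\Big[\frac12|\Delta u-h(u)|^2+|\eta|P(u)-\frac{\eta^2}8u^2\Big]\dix .
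\]
Here, with $q^2=\lambda-1+|\eta|/2$,
\[
 h(r)=\beta(r)-r-q^2r,\qquad P(r)=\frac12rf(r)-F(r)=\sum_{j\ge2}\frac{j-1}{2j(2j-1)}r^{2j}\ge\frac{r^4}{12}.
\]
We set $P=+\infty$ outside $(-1,1)$. The odd function $h$ is strictly convex on $(0,1)$, and has there a single zero $r_1\ge c\min\{1,q\}$. Let $h_1=h$ on $[-r_1,r_1]$ and $h_1=0$ elsewhere, so that $|h_1(r)|\le q^2|r|$. The function $h_2=h-h_1$ is nondecreasing, and $h_1h_2=0$. Truncating $h_2$ and integrating by parts, we get $(-\Delta u,h_2(u))\ge0$. Hence
\[
 \|\Delta u-h(u)\|\ge\|\Delta u-h_1(u)\|.
\]
Now put $u(x)=av(qx)$ with $a^2=|\eta|$. Computing $\calI$ on the admissible domain $q\Omega$, we obtain
\begin{equation}\label{EtoI}
 \calE(u)\ge\frac{|\eta|^3}{32\,q^{n}}\,\calI(v),\qquad
 \delta=\frac{\eta^2}{32q^4},\quad\phi(r)=\frac{h_1(ar)}{aq^2},\quad V(r)=\frac{32P(ar)}{a^4}-4r^2 .
\end{equation}
Since $a\to0$ and $a/q\to0$, hypothesis (H1) holds and we are in case (a). Equality holds in \eqref{EtoI} if $|v|\le2$.

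\subsection{The one-dimensional problem}

Let $\calX^N$ be the closed span of $\cos j\theta$, $j=1,3,5,\dots$, in the $2\pi$-periodic Sobolev space $H^N$. All sums over $i$ or $j$ run over the odd positive integers. We look for a number $\tau$ and functions $U=\sum u_j\cos j\theta$, $S=\sum y_j\cos j\theta$ such that, with $t_j=\tau j^2$,
\begin{align}
 \tau U''-\phi(U)-\delta\sum\kappa(t_j)y_j\cos j\theta&=0,\label{p1}\\
 \tau S''-\phi'(U)S+V'(U)&=0,\label{p2}\\
 \sum j^2\Big(u_jy_j+\frac\delta2\kappa'(t_j)y_j^2\Big)&=0.\label{p3}
\end{align}
The first two relations are the Euler--Lagrange equation of $\calI$ for $U(\sqrt\tau\,x)$. The third expresses stationarity with respect to the period.

\begin{lemm}\label{lem:prof}
System \eqref{p1}--\eqref{p3} has a solution such that $(\tau,U,S)\to(1,\cos\theta,\frac13\cos3\theta)$ in $\RR\times\calX^{20}\times\calX^{20}$.
\end{lemm}

\begin{proof}
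The left-hand sides define a map from a small ball around the limit point into $\calX^{18}\times\calX^{18}\times\RR$. Compare it with the smooth map obtained for $\delta=0$, $\phi=-r$, $V=V_0$. By (H1) and (K), the difference tends to zero on the ball, together with its Lipschitz constant.

The limit map vanishes at the center, because $V_0'(\cos\theta)=\frac83\cos3\theta$. Its differential there sends $(\dot\tau,\dot U,\dot S)$ to
\[
 \big(\dot U''+\dot U-\dot\tau\cos\theta,\quad \dot S''+\dot S-3\dot\tau\cos3\theta+V_0''(\cos\theta)\dot U,\quad \dot y_1+3\dot u_3\big).
\]
The first component determines $\dot\tau$ and the $\dot u_j$ with $j\ge3$. The mean value of $V_0''(\cos\theta)\cos^2\theta$ is $8\neq0$, so the second component determines $\dot u_1$ and the $\dot y_j$ with $j\ge3$. The third then determines $\dot y_1$. Thus the differential is an isomorphism, and the contraction principle gives the result.
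\end{proof}

From now on, a lamella is a function $U(\sqrt\tau\,\nu\cdot x+\theta_0)$. Its energy per unit volume is
\begin{equation}\label{defie}
 e=\frac\delta4\sum\kappa(t_j)y_j^2+\frac1{2\pi}\int_0^{2\pi}V(U)\,\mathrm d\theta\to-1 .
\end{equation}

Next we use the value of $U$ as the independent variable. Let $\mathcal T_j$ be the Chebyshev polynomials, so that $\mathcal T_j(\cos\theta)=\cos j\theta$ and $|\mathcal T_j^{(k)}|\le j^{2k}$ on $[-1,1]$. Then $U(\theta)=K(\cos\theta)$, where $K=\sum u_j\mathcal T_j$ tends to the identity in $C^6([-1,1])$. Hence $K$ is an odd increasing diffeomorphism onto an interval $[-r_*,r_*]$ with $r_*\to1$. In particular, $U$ is a profile.

Given $g\in C^5([-r_*,r_*])$, continue it by its Taylor polynomials of degree five at $\pm r_*$, and multiply the result by $\vartheta(|r|)$. This defines a linear operator $\Ext$ into $C^5(\RR)$, which is uniformly bounded and preserves parity. Set
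\[
 c_j=\Ext(\mathcal T_j\circ K^{-1}),\qquad Y=\sum y_jc_j,\qquad Z=\sum\kappa(t_j)y_jc_j .
\]
These functions are odd and supported in $[-3,3]$. They satisfy $c_j(U)=\cos j\theta$, $Y(U)=S$, and
\begin{equation}\label{cj}
 \|c_j\|_{C^5}\le Cj^{10},\qquad\sum j^{16}|y_j|\le C,\qquad Y\to Y_0:=\vartheta(|r|)\Big(\frac43r^3-r\Big)\quad\text{in }C^5(\RR).
\end{equation}

Let $\sigma_0(r)=1-r^2$. Define $\sigma$ on $[-r_*,r_*]$ by $\sigma(K(s))=\tau(1-s^2)K'(s)^2$, and extend it to $\RR$ as $\sigma_0+\Ext(\sigma-\sigma_0)$. Then $\sigma$ is even, and $\sigma-\sigma_0$ is supported in $[-3,3]$ and tends to zero in $C^5$. The only zeros of $\sigma$ are $\pm r_*$, and they are simple. Every lamella $v$ satisfies
\begin{equation}\label{lamode}
 |\nabla v|^2=\sigma(v),\qquad\Delta v=\tfrac12\sigma'(v).
\end{equation}
Therefore, by \eqref{p1} and the identity $c_j(U)=\cos j\theta$,
\begin{equation}\label{onint}
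 \tfrac12\sigma'=\phi+\delta Z,\qquad \sigma c_j''+\tfrac12\sigma'c_j'+t_jc_j=0\qquad\text{on }[-r_*,r_*].
\end{equation}

\section{Lower bounds for the energy}
\label{sec:est}

Let $v$ be a function of class $H^2$. We write $p=|\nabla v|^2$ and $\nu=\nabla v/|\nabla v|$, choosing the unit vector $\nu$ arbitrarily where $p=0$. In an orthonormal frame whose first vector is $\nu$, let
\[
 D^2v=\begin{pmatrix}v_{\nu\nu}&\bb^{\top}\\ \bb&\BB\end{pmatrix},\qquad T=\tr\BB=\Delta v-v_{\nu\nu}.
\]
The failure of \eqref{lamode} is measured by
\[
 \zeta=\Delta v-\tfrac12\sigma'(v),\qquad d=p-\sigma(v),\qquad\varrho=\frac{d^2}{1+v^2+p}.
\]
We define the \emph{defect} of $v$ by
\[
 \dd[v]=\zeta^2+\varrho+\min\{p,1\}\big(T^2+|\bb|^2+|\BB|^2\big),\qquad\calD(v)=\io\dd[v]\dix .
\]
Since $d=v^2+p-1+o(1)$, we have
\begin{equation}\label{D1}
 c(1+v^2+p)\le\varrho\le C(1+v^2+p)\qquad\text{where }v^2+p\ge2 .
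\end{equation}
Where $|v|\ge r_*$, we have $d\ge-\sigma(v)\ge c(|v|-r_*)$. Together with \eqref{D1}, this gives everywhere
\begin{equation}\label{D2}
 (|v|-r_*)_+^2\le C\varrho .
\end{equation}
The goal of this section is the following estimate.

\begin{prop}\label{prop:main}
Let $\Omega$ be admissible and $\calI(v_0)<\infty$. Then there is $v\in D(A)$ such that
\[
 \calI(v_0)-e|\Omega|\ge c\big(\calD(v)+\|v-v_0\|^2\big).
\]
\end{prop}

We first replace $V$ by a smaller potential of quadratic growth. Set
\[
 \bar r=\max\{-8,\min\{r,8\}\},\qquad\alpha(r)=2r-5\int_0^r\bar s^{\,2}\dis,\qquad V_*(r)=(r\bar r-1)^2-1-r\alpha(r).
\]
Then $V_*=V_0$ on $[-8,8]$, and $V_*\le\min\{V_0,400r^2\}$ on $\RR$. For $|r|\ge8$, $V_*$ is a quadratic polynomial in $|r|$ with positive values. Let
\[
 \widetilde V=\vartheta(|r|/r_0)V+\big(1-\vartheta(|r|/r_0)\big)V_* .
\]
By (H1), $\widetilde V$ is smooth and even, it agrees with $V$ on $[-8,8]$, and
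\begin{equation}\label{Vtilde}
 V_*-o(1)\le\widetilde V\le V,\qquad|\widetilde V''|\le C .
\end{equation}
For $v\in D(A)$, with $z$ as in \eqref{defiI}, we put
\[
 \calJ(v)=\big(z,Y(v)\big)-\frac\delta2\big(Y(v),\kappa(A)Y(v)\big)+\io\widetilde V(v)\dix .
\]
This is finite, because $Y(v)\in H^1(\Omega)$ and $\kappa(t)\le C(1+t)$. It arises from $\calI$ by replacing the convex quadratic term with its tangent at $\delta\kappa(A)Y(v)$. We now bound $\calJ$ from below.

\subsection{Reduction to a local first-order functional}

\begin{lemm}\label{lem:quasi}
For $v\in D(A)$ we have
\begin{equation}\label{quasi}
 \|(A-t_j)c_j(v)\|_{-1}\le Cj^{12}\calD(v)^{1/2}.
\end{equation}
If $b$ is a fixed bounded function on $[0,\infty)$ that is Lipschitz on $[\frac12,\infty)$, then
\begin{equation}\label{mult}
 \|b(A)c_j(v)-b(t_j)c_j(v)\|\le Cj^{13}\calD(v)^{1/2}.
\end{equation}
\end{lemm}

\begin{proof}
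The vector field $N=\vartheta(p)c_j'(v)\nabla v$ is of class $H^1$ and has zero normal component on the boundary. By \eqref{cj} and \eqref{D1}, $|\nabla c_j(v)-N|\le Cj^{10}\sqrt\varrho$. Moreover,
\[
 \dive N+t_jc_j(v)=\vartheta(p)\big(c_j''(v)p+c_j'(v)\Delta v\big)+2\vartheta'(p)c_j'(v)\,p\,v_{\nu\nu}+t_jc_j(v).
\]
This expression vanishes where $|v|\ge3$. Where $|v|<3$ and $p\ge2$, it is bounded by $Cj^{12}(1+|\zeta|+|T|)$, and there $\varrho\ge c$. Where $|v|<3$ and $p<2$, it equals
\[
 c_j''(v)\,d+c_j'(v)\,\zeta+\big(\sigma c_j''+\tfrac12\sigma'c_j'+t_jc_j\big)(v),
\]
and the last term is bounded by $Cj^{12}(|v|-r_*)_+$, thanks to \eqref{onint}. Using \eqref{D2}, we find in all cases $|\dive N+t_jc_j(v)|\le Cj^{12}\dd[v]^{1/2}$. This proves \eqref{quasi}.

We may assume $t_j\ge\frac34$. Considering $t\le2t_j$ and $t\ge2t_j$ separately, we get
\[
 |b(t)-b(t_j)|\le Cj\,|t-t_j|\,(1+t)^{-1/2}\qquad(t\ge0).
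\]
So \eqref{mult} follows from \eqref{quasi}.
\end{proof}

Define
\[
 G_0=-Y_0',\qquad H_0=V_*+1+rY_0 .
\]
On $[-2,2]$ we have $G_0=1-4r^2$ and $H_0=\sigma_0G_0$.

\begin{lemm}\label{lem:local}
There are even functions $G,H$, independent of $n$ and $\Omega$, such that for all $v\in D(A)$
\begin{equation}\label{local}
 \Big|\calJ(v)-e|\Omega|-\io\big(G(v)p+H(v)\big)\dix\Big|\le C\delta\,\calD(v).
\end{equation}
The function $H$ is continuous with at most quadratic growth, and
\begin{gather}
 G\to G_0\ \text{ in }C^4(\RR),\qquad H\to H_0\ \text{ in }C^4([-2,2]),\qquad H\ge H_0-o(1)\ \text{ on }\RR,\label{GH1}\\
 H=\sigma G\ \text{ on }[-r_*,r_*],\qquad\int_{-r_*}^{r_*}G\sqrt\sigma\dir=0.\label{GH2}
\end{gather}
\end{lemm}

\begin{proof}
Let $a_{ij}+s_{ij}t$ be the affine function interpolating $\kappa$ at $t_i$ and $t_j$; for $i=j$ we take the tangent at $t_j$. The coefficients are symmetric in $i,j$, and $|s_{ij}|\le C$, $|a_{ij}|\le Ci^2$. We have
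\[
 \kappa(t)=a_{ij}+s_{ij}t+(t-t_i)(t-t_j)w_{ij}(t),\qquad|w_{ij}(t)|\le\frac{Ci^2j^2}{1+t}.
\]
Indeed, for $\frac12\le t\le2\max\{t_i,t_j\}$ the bound on $\kappa''$ gives $|w_{ij}|\le C$. For the other $t\ge0$, the estimate follows from $\kappa(t)\le C(1+t)$ and $|t-t_i||t-t_j|\ge c(1+t)^2$.

By \eqref{quasi}, the contribution of $w_{ij}$ to $(c_i(v),\kappa(A)c_j(v))$ is bounded by $Ci^{14}j^{14}\calD(v)$. We sum over $i,j$, and integrate $(\Delta v,Y(v))$ by parts. This gives \eqref{local} with
\[
 G=-Y'-\frac\delta2\sum_{i,j}y_iy_js_{ij}c_i'c_j',\qquad
 H=\widetilde V-e-\phi Y-\frac\delta2\sum_{i,j}y_iy_ja_{ij}c_ic_j .
\]
Property \eqref{GH1} follows from (H1), \eqref{defie}, \eqref{cj} and \eqref{Vtilde}.

To prove \eqref{GH2}, consider $v(x)=U(\sqrt\tau\,x)$ on one period of the real line. By \eqref{lamode}, the variational derivative of $\int(G(v)v_x^2+H(v))\dix$ at this function is
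\[
 -2G(v)v_{xx}-G'(v)v_x^2+H'(v)=(H-\sigma G)'(v).
\]
We can also compute it term by term from the formulas for $G$ and $H$. Since $-\partial_x^2c_j(v)=t_jc_j(v)$ and $a_{ij}+s_{ij}t_j=\kappa(t_j)$, the result is
\[
 Y'(v)\big[v_{xx}-\phi(v)-\delta Z(v)\big]+\big[\partial_x^2Y(v)-\phi'(v)Y(v)+V'(v)\big].
\]
This vanishes by \eqref{p1} and \eqref{p2}. So $H-\sigma G$ is constant on $[-r_*,r_*]$.

By orthogonality of the harmonics, the mean value of $G(v)v_x^2=(\sigma G)(v)$ over a period is
\[
 -\frac12\sum t_j\Big(u_jy_j+\frac\delta2\kappa'(t_j)y_j^2\Big),
\]
which is zero by \eqref{p3}. After the substitution $r=v(x)$, this is the second relation in \eqref{GH2}. Finally, $G(v)v_x^2+H(v)$ has mean value zero, by \eqref{p1} and \eqref{defie}. Hence so has $(H-\sigma G)(v)$, and the constant is zero.
\end{proof}

\subsection{The null Lagrangian}

The next lemma is the central step of the proof.

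\begin{lemm}\label{lem:key}
For every $v\in D(A)$,
\begin{equation}\label{key}
 \io\big(G(v)p+H(v)\big)\dix\ge c\,\calD(v)-C\|\zeta\|^2 .
\end{equation}
\end{lemm}

\begin{proof}
Finite sums of eigenfunctions are dense in $D(A)$, and $\calD$ is lower semicontinuous on $H^2(\Omega)$ by Fatou's lemma. The other terms in \eqref{key} are continuous. So we may assume that $v$ is smooth up to the boundary.

\medskip\noindent{\bf Step 1. A pointwise identity.}~~Given functions $\Phi(r,p)$ and $\Psi(r,p)\ge0$, consider the vector field
\[
 X=\Phi(v,p)\nabla v+\Psi(v,p)\big(\Delta v\,\nabla v-D^2v\,\nabla v\big).
\]
On the boundary, $X\cdot\bn=-\frac12\Psi\,\partial_{\bn}p$. The Neumann condition and convexity give $\partial_{\bn}p\le0$. Hence, for every admissible $\Omega$,
\begin{equation}\label{flux}
 \io\dive X\dix\ge0 .
\end{equation}
Regarding $\bb$ as a vector orthogonal to $\nu$, we have
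\begin{gather*}
 \nabla p=2\sqrt p\,(v_{\nu\nu}\nu+\bb),\qquad\Delta v\,\nabla v-D^2v\,\nabla v=\sqrt p\,(T\nu-\bb),\\
 \dive\big(\Delta v\,\nabla v-D^2v\,\nabla v\big)=(\Delta v)^2-|D^2v|^2=2v_{\nu\nu}T-2|\bb|^2+T^2-|\BB|^2 .
\end{gather*}
Setting $\psi=2\partial_p(p\Psi)$, we obtain
\[
 \dive X=p\Phi_r+2p\Phi_pv_{\nu\nu}+\Phi\Delta v+p\Psi_rT+\psi\big(v_{\nu\nu}T-|\bb|^2\big)+\Psi\big(T^2-|\BB|^2\big).
\]
We substitute $v_{\nu\nu}=\Delta v-T$ and $\Delta v=\frac12\sigma'+\zeta$. This yields
\begin{equation}\label{master}
 Gp+H-\dive X=R-\Xi\zeta+QT-\psi\zeta T+(\psi-\Psi)T^2+\psi|\bb|^2+\Psi|\BB|^2,
\end{equation}
where
\[
 \Xi=\Phi+2p\Phi_p,\qquad R=Gp+H-p\Phi_r-\tfrac12\sigma'\Xi,\qquad Q=2p\Phi_p-p\Psi_r-\tfrac12\sigma'\psi .
\]
These three quantities, like $d$ and $\varrho$, are functions of $(r,p)\in\RR\times[0,\infty)$ evaluated at $r=v$.

Let $\psi_0=2\min\{p,3\}$. We shall choose $\Phi$ and $\Psi$ so that
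\begin{equation}\label{goal}
 \Psi\ge\tfrac18\psi_0,\qquad\Psi+\tfrac38\psi_0\le\psi\le2\psi_0,\qquad\Xi^2\le C\varrho,\qquad R-\frac{2Q^2}{\psi_0}\ge c\varrho .
\end{equation}
At $p=0$ we shall have $Q=0$, and the quotient is read as zero. These bounds imply the lemma. Indeed, Young's inequality gives
\[
 |QT|\le\tfrac18\psi_0T^2+\frac{2Q^2}{\psi_0},\qquad|\psi\zeta T|\le\tfrac18\psi_0T^2+C\zeta^2,\qquad|\Xi\zeta|\le\tfrac c2\varrho+C\zeta^2 .
\]
So the right-hand side of \eqref{master} is at least $\frac c2\varrho+\frac18\psi_0(T^2+|\bb|^2+|\BB|^2)-C\zeta^2$. Integrating and using \eqref{flux}, we get \eqref{key}.

\medskip\noindent{\bf Step 2. The limit problem.}~~Let $m(p)=p$ for $p\le3$, and $m(p)=3+3\ln(p/3)$ for $p\ge3$. Then $2pm'=\psi_0$, $pm'\le m\le p$ and $m^2\le12p$. Define
\[
 \Phi_0=\alpha(r)-Y_0(r)-\bar r\,m(p),\qquad\Psi_0=\frac1{2p}\int_0^p\psi_0(s)\dis .
\]
The corners of $\bar r$ cause no difficulty, since $X$ remains Lipschitz and $p=0$ a.e.\ on $\{|v|=8\}$. We have $2\partial_p(p\Psi_0)=\psi_0$. As $\psi_0$ is concave and nondecreasing,
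\begin{equation}\label{Psi0}
 \tfrac14\psi_0\le\Psi_0\le\tfrac12\psi_0 .
\end{equation}
Let $\Xi_0,R_0,Q_0$ be formed from $\Phi_0,\Psi_0,G_0,H_0,\sigma_0$. Direct substitution gives
\begin{gather*}
 \Xi_0=\alpha-Y_0-\bar r(m+2pm'),\qquad Q_0=(r-\bar r)\psi_0,\\
 R_0=(r\bar r-1)^2+(5\bar r^2-2)p+pm\,\mathbf 1_{\{|r|<8\}}-r\bar r(m+2pm').
\end{gather*}
There are three cases.
\begin{itemize}
\item If $|r|<8$ and $p\le3$, then $Q_0=0$ and $R_0=(r^2+p-1)^2$.
\item If $|r|<8$ and $p\ge3$, then $Q_0=0$. Since $m\ge3$ and $m+2pm'\le3p$, we have $R_0\ge(r^2-1)^2+(2r^2+1)p$.
\item If $|r|\ge8$, then $(r\bar r-1)^2\ge48r^2$ and $r\bar r(m+2pm')\le24|r|m\le32r^2+54p$. Thus $R_0\ge16r^2+264p$, while $2Q_0^2/\psi_0\le12r^2$.
\end{itemize}
Consequently,
\begin{equation}\label{outer0}
 R_0-\frac{2Q_0^2}{\psi_0}\ge c(1+r^2+p),\qquad\Xi_0^2\le C(1+r^2+p)\qquad\text{if }r^2+p\ge2 .
\end{equation}
We also record that
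\begin{equation}\label{inner0}
 \Phi_0=-r(p-3\sigma_0),\qquad\Psi_0=\tfrac12p\qquad\text{if }r^2+p\le3 .
\end{equation}
(Used without truncation, these polynomials give the identity \eqref{model}.)

\medskip\noindent{\bf Step 3. Two differential equations.}~~Let $k\in\{\frac32,2\}$, and let $g\in C^3([-r_*,r_*])$ satisfy $\int_{-r_*}^{r_*}g\sigma^{k-1}\dir=0$. The equation $\sigma w'+k\sigma'w=g$ on $(-r_*,r_*)$ has exactly one bounded solution, namely
\[
 w(r)=\sigma(r)^{-k}\int_{-r_*}^rg\,\sigma^{k-1}\dis .
\]
Conversely, the integral condition is necessary for a bounded solution to exist. Moreover,
\begin{equation}\label{odeest}
 \|w\|_{C^3}\le C\|g\|_{C^3}.
\end{equation}
To see this, write $\sigma(x-r_*)=x\varsigma(x)$ for $0\le x\le r_*$. Then $\varsigma\ge c$, $\|\varsigma\|_{C^3}\le C$, and
\[
 w(x-r_*)=\varsigma(x)^{-k}\int_0^1s^{k-1}\varsigma(sx)^{k-1}g(sx-r_*)\dis .
\]
This gives the bound on $[-r_*,0]$. On $[0,r_*]$ we argue in the same way, since the integral condition allows us to integrate from $r_*$.

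By \eqref{GH2}, there is therefore a $C^3$ solution of
\begin{equation}\label{odegamma}
 \sigma\gamma'+\tfrac32\sigma'\gamma=-G\qquad\text{on }[-r_*,r_*].
\end{equation}
It is odd, by uniqueness. Hence $\int_{-r_*}^{r_*}\gamma\sigma\dir=0$, and there is also a $C^3$ solution of
\begin{equation}\label{odechi}
 \sigma\chi'+2\sigma'\chi=2\gamma\qquad\text{on }[-r_*,r_*].
\end{equation}
The functions $\gamma+r$ and $\chi-\frac12$ solve the same equations with right-hand sides $-G+\sigma+\frac32r\sigma'$ and $2\gamma-\sigma'$, respectively. Applying \eqref{odeest} to each in turn, we see that both tend to zero in $C^3$. We continue $\gamma$ and $\chi$ by their cubic Taylor polynomials at $\pm r_*$. Then
\begin{equation}\label{gammachi}
 \gamma\to-r,\qquad\chi\to\tfrac12\qquad\text{in }C^3([-2,2]).
\end{equation}

\medskip\noindent{\bf Step 4. The exact null Lagrangian.}~~We take
\[
 \Phi=\Phi_0+\vartheta(r^2+p)\big[\gamma\,(p-3\sigma)-\Phi_0\big],\qquad\Psi=\Psi_0+\vartheta(r^2+p)\big(\chi-\tfrac12\big)p .
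\]
By \eqref{GH1}, \eqref{inner0} and \eqref{gammachi}, the following hold uniformly on $\RR\times[0,\infty)$:
\begin{gather*}
 |\Psi-\Psi_0|+|\psi-\psi_0|+|Q-Q_0|\le o(1)\psi_0,\qquad|\Xi-\Xi_0|\le o(1),\\
 R\ge R_0-o(1)(1+r^2+p).
\end{gather*}
In view of \eqref{Psi0}, the conditions on $\Psi$ and $\psi$ in \eqref{goal} hold everywhere. By \eqref{outer0} and \eqref{D1}, the other two hold where $r^2+p\ge2$.

It remains to consider $r^2+p\le2$. There $\frac13d^2\le\varrho\le d^2$, and
\[
 \Phi=\gamma\,(p-3\sigma),\qquad\Psi=\chi p,\qquad\psi=4\chi p .
\]
Expanding the definitions of $\Xi$, $R$ and $Q$, we find
\[
 \Xi=3\gamma d,\qquad R=-\gamma'd^2+E_1+(p+\sigma)E_2,\qquad Q=-\chi'p\,d+pE_3,
\]
with
\[
 E_1=H-\sigma G,\qquad E_2=G+\sigma\gamma'+\tfrac32\sigma'\gamma,\qquad E_3=2\gamma-\sigma\chi'-2\sigma'\chi .
\]
The functions $E_1,E_2,E_3$ vanish on $[-r_*,r_*]$, by \eqref{GH2}, \eqref{odegamma} and \eqref{odechi}. They tend to zero in $C^2([-2,2])$, by \eqref{GH1} and \eqref{gammachi}. So they are bounded by $o(1)(|r|-r_*)_+^2$, and hence by $o(1)d^2$. It follows that $R=(1+o(1))d^2$ and $|Q|\le o(1)\,p\,|d|$. This completes the proof of \eqref{goal}.
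\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

Since $\delta\to0$, Lemmas~\ref{lem:local} and~\ref{lem:key} give
\begin{equation}\label{Jlow}
 \calJ(v)-e|\Omega|\ge c\,\calD(v)-C\|\zeta\|^2\qquad\text{for all }v\in D(A).
\end{equation}
It remains to absorb the last term. We have
\[
 \zeta=z-\delta Z(v)+g(v),\qquad g=\phi+\delta Z-\tfrac12\sigma' .
\]
The function $g$ vanishes on $[-r_*,r_*]$ by \eqref{onint}, and tends to zero in $C^1$ on compact intervals. For $|r|\ge3$ it equals $\phi(r)+r$. In case (b) this is zero. In case (a) it is bounded by $2|r|$, while $V-\widetilde V\ge V_0-400r^2\ge r^4$ for large $|r|$. In both cases, then,
\[
 g(r)^2\le o(1)\big[(|r|-r_*)_+^2+(V-\widetilde V)(r)\big]\qquad\text{on }\RR,
\]
and in case (b) the term $V-\widetilde V$ is not needed. By \eqref{D2},
\begin{equation}\label{zeta}
 \|\zeta\|^2\le2\|z-\delta Z(v)\|^2+o(1)\calD(v)+o(1)\io(V-\widetilde V)(v)\dix,
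\end{equation}
again without the last term in case (b).

\medskip\noindent{\bf Case (a).}~~Take $v=v_0$, which belongs to $D(A)$. Here $Z=Y$ and
\[
 \calI(v)=\calJ(v)+\frac1{2\delta}\|z-\delta Z(v)\|^2+\io(V-\widetilde V)(v)\dix .
\]
The assertion follows from \eqref{Jlow} and \eqref{zeta}.

\medskip\noindent{\bf Case (b).}~~Now $\kappa$ may be unbounded, and $v_0$ need not lie in $H^2(\Omega)$. We therefore regularize it. Let $\widetilde\calI$ be the functional \eqref{defiI} with $\widetilde V$ in place of $V$, and let $v$ minimize $\widetilde\calI(v)+\frac12\|v-v_0\|^2$. A minimizer exists by the direct method, since $\widetilde V$ is bounded below and $M(t)\ge ct$ for $t\ge2$. Clearly,
\begin{equation}\label{prox}
 \widetilde\calI(v)+\tfrac12\|v-v_0\|^2\le\calI(v_0).
\end{equation}
Put $w=\widetilde V'(v)+v-v_0\in L^2(\Omega)$. Varying one eigenmode at a time, we get
\[
 (A-1)^2v=-\delta\kappa(A)w
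\]
on every mode. This includes the constant mode when $\kappa(0)=0$, because $v$ then has zero mean. As $\kappa(1)>0$, the function $w$ is orthogonal to the kernel of $A-1$. So there is $y\in D(A)$ with $(A-1)y=w$, and then
\[
 z=(1-A)v=\delta\kappa(A)y\in L^2(\Omega).
\]
In particular, $v\in D(A)$. With $\xi=y-Y(v)$, completing the square gives
\begin{equation}\label{square}
 \widetilde\calI(v)=\calJ(v)+\frac\delta2\big(\xi,\kappa(A)\xi\big).
\end{equation}

Write $\kappa(t)=\kappa_0(t)+(t-1)\kappa_1(t)$, where $\kappa_0=\vartheta\kappa$ and $\kappa_1=(1-\vartheta)\kappa/(t-1)$. Both functions are admissible in \eqref{mult}, and $\kappa_0^2\le C\kappa$. We have
\[
 \delta^{-1}z=\kappa_0(A)\xi+\kappa_0(A)Y(v)+\kappa_1(A)\widetilde V'(v)+\kappa_1(A)(v-v_0).
\]
By \eqref{p2}, $\widetilde V'=\sum(t_j-1)y_jc_j$ on $[-r_*,r_*]$. Both sides are uniformly Lipschitz on $\RR$, so they differ by at most $C(|r|-r_*)_+$. Thus, by \eqref{D2}, \eqref{mult} and \eqref{cj}, the sum of the two middle terms differs from
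\[
 \sum\big[\kappa_0(t_j)+(t_j-1)\kappa_1(t_j)\big]y_jc_j(v)=Z(v)
\]
by at most $C\calD(v)^{1/2}$ in $L^2(\Omega)$. Hence
\[
 \|z-\delta Z(v)\|^2\le C\delta^2\Big[\big(\xi,\kappa(A)\xi\big)+\|v-v_0\|^2+\calD(v)\Big].
\]
Combining this with \eqref{Jlow}--\eqref{square}, we arrive at
\[
 \calI(v_0)-e|\Omega|\ge\big(c-o(1)\big)\calD(v)+\Big(\frac\delta2-C\delta^2\Big)\big(\xi,\kappa(A)\xi\big)+\Big(\frac12-C\delta^2\Big)\|v-v_0\|^2 .
\]
This proves the proposition.\qed

\section{Uniqueness and large domains}
\label{sec:uniq}

From now on the parameters are fixed, far enough along the sequence for the preceding results to hold.

\begin{lemm}\label{lem:rigid}
{\rm(1)} If $O\subset\RR^n$ is open and connected, $v\in H^2_{\rm loc}(O)$ and $\dd[v]=0$ a.e., then $v$ is a lamella.

{\rm(2)} Given $\ell,\iota>0$, there is $\varsigma_0>0$ with the following property. If $v\in H^2(B_{2\ell})$ and $\int_{B_{2\ell}}\dd[v]\dix<\varsigma_0$, then $v$ lies within distance $\iota$ of a lamella in $L^2(B_\ell)$.
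\end{lemm}

\begin{proof}
(1) The function $v$ satisfies \eqref{lamode}. So $|v|\le r_*$, and $v\in C^3(O)$ by elliptic regularity. It is not constant, because $\sigma$ and $\sigma'$ have no common zero. On a small ball where $\nabla v\ne0$ we have $\bb=0$ and $\BB=0$, so $\nu$ is constant there. On that ball $v$ is a function of $\nu\cdot x$ solving $v'=\sqrt{\sigma(v)}$, and hence it agrees with a lamella $\hat v$. Since $|\Delta(v-\hat v)|\le C|v-\hat v|$ in $O$, unique continuation gives $v=\hat v$.

(2) Otherwise there is a sequence $v_i$ with $\int_{B_{2\ell}}\dd[v_i]\dix\to0$ that stays at distance greater than $\iota$ from all lamellae. By \eqref{D1} it is bounded in $H^1(B_{2\ell})$, so a subsequence converges in $L^2(B_{2\ell})$. Then $\Delta v_i=\frac12\sigma'(v_i)+\zeta_i$ converges in $L^2(B_{2\ell})$ as well, and $v_i$ converges in $H^2_{\rm loc}$. By Fatou's lemma the limit has zero defect. This contradicts (1).
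\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:FCH} and~\ref{thm:gen}]
We check Definition~\ref{def:lam} for $\calI$. Property (i) is contained in Proposition~\ref{prop:main}.

If $\calI(v_0)=e|\Omega|$, the same proposition gives $v_0=v\in D(A)$ and $\calD(v)=0$. So $v_0$ is a lamella, by Lemma~\ref{lem:rigid}(1). Conversely, let $v=U(\theta)\in D(A)$, with $\theta=\sqrt\tau\,\nu\cdot x+\theta_0$. For every integer $k\ge1$, the function $\cos k\theta=\mathcal T_k(K^{-1}(v))$ belongs to $D(A)$. It is therefore an eigenfunction with eigenvalue $\tau k^2$, and it has zero mean. Hence the mean over $\Omega$ of any continuous, even, $2\pi$-periodic function of $\theta$ equals its mean over a period. By \eqref{p1} and \eqref{defie}, $\calI(v)=e|\Omega|$. This proves (ii).

For (iii), let $v$ be given by Proposition~\ref{prop:main}, and apply Lemma~\ref{lem:rigid}(2) with $\iota/2$ in place of $\iota$. For each $x\in\calS_{\ell,\iota}(v_0)$ we obtain
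\[
 \int_{B_{2\ell}(x)}\big(\dd[v]+|v-v_0|^2\big)\ge\min\{\varsigma_0,\iota^2/4\}.
\]
Integrating in $x$ and using Fubini's theorem, we get
\[
 \min\{\varsigma_0,\iota^2/4\}\,|\calS_{\ell,\iota}(v_0)|\le|B_{2\ell}|\big(\calD(v)+\|v-v_0\|^2\big)\le C\big(\calI(v_0)-e|\Omega|\big).
\]

We now undo the rescalings of Section~\ref{subsec:scale}, recalling that \eqref{EtoI} is an equality on lamellae. This gives Theorem~\ref{thm:FCH} with
\[
 U_*=|\eta|^{1/2}U,\qquad k_*=q\sqrt\tau,\qquad e_*=|\eta|^3e/32,
\]
and Theorem~\ref{thm:gen} with
\[
 U_*=(4\epsi/3)^{1/2}U,\qquad k_*=\sqrt\tau,\qquad e_*=\epsi^2e/6 .
\]
The asymptotic formulas follow from Lemma~\ref{lem:prof} and \eqref{defie}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:large}]
By (i) and (iii), it suffices to find a competitor of zero mean with energy at most $e_*|L\Omega|+O(L^{n-1})$.

For $\calE$, start from a lamella. Its mean is zero and its energy density has mean $e_*$. A periodic function of $\nu\cdot x$ with zero mean is the divergence of a bounded vector field. So the integrals of the lamella and of its energy density over $L\Omega$ are $O(L^{n-1})$ and $e_*|L\Omega|+O(L^{n-1})$, respectively; for a torus we integrate over a fundamental cell. Multiply the lamella by a cutoff that vanishes near the boundary, equals one at distance at least one from it, and has derivatives bounded independently of $L$. Then subtract the mean value, which is $O(L^{-1})$. For large $L$ the resulting function takes values in a fixed compact subset of $(-1,1)$. Each of the two operations changes the energy by $O(L^{n-1})$.

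For \eqref{SH} and \eqref{OK} on a cube with a vertex at the origin, take $U_*(kx_1)$, where $k=k_*+O(L^{-1})$ is chosen so that the side is a multiple of $2\pi/k$. The mean energy of this function is smooth in $k$ and equals $e_*$ at $k=k_*$, which gives the required bound.
\end{proof}

\end{document}
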